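\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CA}{\mathcal A}
\newcommand{\CO}{\mathcal O}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Displacement of energy levels]{Graph selectors, Ma\~n\'e's critical value and the displacement of energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cieliebak, Frauenfelder and Paternain proposed that, over a closed manifold of zero Euler characteristic, the energy levels below Ma\~n\'e's critical value are displaceable. We show that this is false on the two-torus: there are exact magnetic fields with arbitrarily long intervals of non-displaceable subcritical levels. The proof changes the symplectic form inside an energy sublevel so as to create an exact Lagrangian, and then uses the Floer theory of exact Lagrangians in cotangent bundles. We also show that the proposal is true in dimension at least four. There a compact fiberwise convex set is non-displaceable exactly when it has a generalized graph selector on the universal cover.
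\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge 2$, let $\pi:T^*M\to M$ be the projection and let $\lambda$ be the Liouville form. A closed two-form $\sigma$ on $M$ determines the twisted symplectic form
$$\omega_\sigma=d\lambda+\pi^*\sigma .$$
A compact subset of $(T^*M,\omega_\sigma)$ is \emph{displaceable} if it is disjoint from its image under some compactly supported Hamiltonian diffeomorphism. We use a tilde for lifts to the universal cover $\widetilde M$.

Let $H:T^*M\to\R$ be a Tonelli Hamiltonian, so that $H$ is smooth, and is superlinear with positive definite Hessian on every fiber. We write $W_k=\{H\le k\}$ and $\Sigma_k=\{H=k\}$. The \emph{Ma\~n\'e critical value} is
\begin{equation}\label{eq:c}
c(H,\sigma)=\inf_{d\theta=-\widetilde\sigma}\ \sup_{q\in\widetilde M}\widetilde H(q,\theta_q)\ \in\ \R\cup\{+\infty\}.
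\end{equation}
The infimum runs over the smooth one-forms on $\widetilde M$ whose graph is Lagrangian. The main example is the magnetic system $H=\frac12|p|^2+U(q)$, for which the sign of $\widetilde\sigma$ in \eqref{eq:c} is irrelevant.

Critical values are tied to symplectic topology by graph selectors \cite{PPS,BS}. Amorim, Oh and Oliveira dos Santos \cite{AOS} constructed a selector for every closed exact Lagrangian $L$ in the cotangent bundle of a closed orientable manifold. This is a Lipschitz function whose differential lies in $L$ almost everywhere. Their construction uses spectral invariants against the cotangent fibers, and it rests on the fact that Floer theory cannot tell $L$ from the zero section \cite{Ab,Kr}. If $L\subset W_k$, convexity lets one smooth the selector, and so $k$ is at least the critical value. We use the following version of the generalized selectors of \cite{BS,AOS}.

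\begin{defn}\label{def:sel}
Let $K\subset T^*M$ be compact and let $\widehat K$ be its fiberwise convex hull. A \emph{generalized graph selector} of $K$ consists of a smooth one-form $\theta_0$ on $\widetilde M$ with $d\theta_0=-\widetilde\sigma$ and a locally Lipschitz function $f:\widetilde M\to\R$, such that $\theta_0(q)+df(q)$ projects to a point of $\widehat K$ for almost every $q$.
\end{defn}

A sublevel $W_k$ with $k<c(H,\sigma)$ has no such selector, so it lacks the usual reason for being non-displaceable. Among the ``paradigms'' which Cieliebak, Frauenfelder and Paternain \cite[Section 1]{CFP} put forward for magnetic systems are the following two.
\begin{itemize}
\item[(I)] If $k\ge c(H,\sigma)$, then $\Sigma_k$ is not displaceable.
\item[(II)] If $k<c(H,\sigma)$ and $\chi(M)=0$, then $\Sigma_k$ is displaceable.
\end{itemize}
The condition $\chi(M)=0$ removes the obstruction coming from the self-intersection of the zero section. Statement (I) was proved by Merry \cite{Me} for orientable $M$; see also \cite{BF}. Statement (II) holds when $\sigma=0$ and in a number of homogeneous examples \cite{BP,CFP}. For general $\sigma\ne0$ it is known at sufficiently low energy, by work of Laudenbach--Sikorav \cite{LS2} and Polterovich \cite{Po}; see also \cite{Sch}. As far as we know, the general case has remained open.

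Our main result is that (II) is false.

\begin{thm}\label{thm:torus}
Let $H=\frac12|p|^2+U(q)$ be given by any Riemannian metric and any potential on $\T^2$, and let $\max U<k_0<k_1$. There is an exact two-form $\sigma$ on $\T^2$ such that $k_1<c(H,\sigma)<\infty$ and $\Sigma_k$ is not displaceable in $(T^*\T^2,\omega_\sigma)$ for any $k\ge k_0$.
\end{thm}

The magnetic field is explicit. It consists of a strong spot and a weak compensating field of the opposite sign. The rigidity in Theorem \ref{thm:torus} is of an unusual kind. For $k\in[k_0,k_1]$ the sublevel $W_k$ is displaced by a symplectic isotopy, it contains no closed exact Lagrangian, and its product with the zero section of $T^*S^1$ is displaceable (Remark \ref{rem:features}).

To prove the theorem we supply the missing Lagrangian. We add to the symplectic form a Thom form supported in $W_k$, chosen so that a graph in $W_k$ becomes Lagrangian. This is possible because a Thom form of the zero section has degree two when $n=2$. If $W_k$ were displaceable, we could make the same change in a disjoint copy of it. A linking number computation and Moser's argument would then give two disjoint exact Lagrangians in the standard $T^*\T^2$, against the Floer-theoretic result that underlies \cite{AOS}. The change of form is in the spirit of inflation \cite{LM}. Contreras, Macarini and Paternain \cite{CMP} observed that the homology class of the fiber of a circle bundle over $\T^2$ allows a critical level to be of contact type, and we exploit the same class.

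In high dimensions nothing of the sort can happen, and selectors are the only obstruction to displacement.

\begin{thm}\label{thm:high}
Suppose that $n\ge4$ and $\chi(M)=0$, and let $\sigma$ be any closed two-form.
\begin{itemize}
\item[(a)] For a compact set $K\subset T^*M$, the hull $\widehat K$ is displaceable if and only if $K$ has no generalized graph selector.
\item[(b)] For a Tonelli Hamiltonian $H$, the level $\Sigma_k$ is displaceable if and only if $k<c(H,\sigma)$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:all}
Suppose that $n\ge 4$ and $\chi(M)=0$. Then all compact subsets of $(T^*M,\omega_\sigma)$ are displaceable if and only if $\widetilde\sigma$ has no bounded primitive.
\end{cor}

\begin{proof}
For $H=\frac12|p|^2$ the sublevels exhaust $T^*M$, and $c(H,\sigma)=\infty$ exactly when there is no bounded primitive. Apply Theorem \ref{thm:high}; its proof displaces $W_k$ together with $\Sigma_k$.
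\end{proof}

One implication of Theorem \ref{thm:high} comes from the spectral invariants that define selectors. It holds in every dimension and gives a short new proof of (I). For the other implication we turn the absence of a selector into a loop of negative action. We then make every orbit of a non-vanishing vector field run along this loop many times, using a version of Wilson's plug \cite{Wi}. Vector fields were used to displace non-Lagrangian submanifolds in \cite{LS2,Po}, following ideas of Sullivan \cite{Su}.

We do not settle dimension three. There we obtain (II) only when a loop of negative action bounds an embedded disc; see Question \ref{q}.

\section{Inflatable graphs}\label{sec:infl}

In this section $\T^2=\R^2/\Z^2$ carries its flat metric, and $T^*\T^2=\T^2\times\R^2$ carries the untwisted form $\omega=d\lambda$. We use the same symbol for a form on $\T^2$ and for its pull-back to $T^*\T^2$. Given a one-form $\theta$ and $\delta>0$, put
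$$W(\theta,\delta)=\{(q,p)\mid |p-\theta_q|\le\delta\},\qquad d\theta=B\,dq_1\wedge dq_2,\qquad B^-=\max(-B,0).$$
We denote by $\Gamma:\T^2\to T^*\T^2$ the section $q\mapsto(q,\theta_q)$.

\begin{defn}\label{def:infl}
The form $\theta$ is \emph{$\delta$-inflatable} if there is $a>0$ such that at each point of $\T^2$ at least one of the following holds:
\begin{itemize}
\item[(a)] $|\theta|^2<aB$;
\item[(b)] $4|\theta|/\delta+4aB^-/\delta^2<1$.
\end{itemize}
\end{defn}

Thus $\theta$ is allowed to be large wherever $B$ is large and positive. The name is explained by the next proposition.

\begin{prop}\label{prop:infl}
Let $\theta$ be $\delta$-inflatable. There is a smooth one-form $\alpha$ on $T^*\T^2$ with the following properties.
\begin{enumerate}
\item $d\alpha$ is supported in $W(\theta,\delta)$, and its integral over a fiber is not zero.
\item $\alpha$ is bounded for the flat metric on $\T^2\times\R^2$.
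\item $\Gamma^*(\lambda+\alpha)=0$.
\item $\omega+t\,d\alpha$ is symplectic for all $t\in[0,1]$.
\end{enumerate}
\end{prop}

\begin{proof}
Introduce polar coordinates by $p-\theta_q=r(\cos\tau,\sin\tau)$. Choose a smooth non-decreasing function $\kappa:[0,\infty)\to[0,1]$ with $\kappa(0)=0$, $\kappa=1$ on $[1,\infty)$, $\kappa(s)\ge s$ on $[0,1]$ and $\kappa'\le2$. Put $g(r)=\kappa(r^2/\delta^2)$ and
$$\alpha=g(r)\,(\theta-a\,d\tau)-\theta .$$
This form is smooth, because $r^2d\tau$ and $g/r^2$ are smooth. For $r\ge\delta$ it equals $-a\,d\tau$, which is closed and of size $O(1/r)$. On a fiber it restricts to $-a\,g\,d\tau$, so the fiber integral of $d\alpha$ is $-2\pi a$. Moreover $\Gamma^*\alpha=-\theta=-\Gamma^*\lambda$. This proves (1), (2) and (3).

For (4) it suffices to consider $r\le\delta$. Set
$$e=\cos\tau\,dq_1+\sin\tau\,dq_2,\qquad e^\perp=-\sin\tau\,dq_1+\cos\tau\,dq_2,\qquad v=(\cos\tau,\sin\tau),$$
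and $G=1-t+tg$, so that $g\le G\le1$. We have $de=d\tau\wedge e^\perp$, $e\wedge e^\perp=dq_1\wedge dq_2$ and
$$\lambda+t\alpha=r\,e+G\,\theta-ta\,g\,d\tau .$$
Hence, for $r>0$,
$$\omega+t\,d\alpha=dr\wedge\big(e+tg'\theta-tag'\,d\tau\big)+\big(r\,d\tau+GB\,e\big)\wedge e^\perp .$$
Since $\theta$ equals $\theta(v)\,e$ modulo $e^\perp$, squaring gives
\begin{equation}\label{eq:P}
(\omega+t\,d\alpha)^2=P\,\omega^2,\qquad P=1+tg'\Big(\theta(v)+\frac{aGB}{r}\Big).
\end{equation}
Write $y=r/\delta^2$. For $0<r\le\delta$ we have $y\le1/\delta$, $0\le g'\le4y$ and $G/r\ge g/r\ge y$. Over a point where (a) holds, $B$ is positive and
$$P\ge1-4y\max\big(|\theta|-aBy,\,0\big)\ge1-\frac{|\theta|^2}{aB}>0 .$$
Over a point where (b) holds,
$$P\ge1-g'|\theta|-a\frac{g'}{r}B^-\ge1-\frac{4|\theta|}{\delta}-\frac{4aB^-}{\delta^2}>0 .$$
These lower bounds do not depend on $r$, so by continuity they also hold at $r=0$.
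\end{proof}

An inflatable form can be arbitrarily far from the closed forms.

\begin{lem}\label{lem:example}
For all $\delta,\Lambda>0$ there are a $\delta$-inflatable form $\theta$ and $\epsilon\in(0,\frac18)$ such that
\begin{equation}\label{eq:flux}
\int_{|q|\le\epsilon}d\theta=2\pi\epsilon\Lambda .
\end{equation}
\end{lem}

\begin{proof}
Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. On the fundamental domain $[-\frac12,\frac12]^2$ define
$$\theta=\chi(|q|)\,\frac{2\Lambda\epsilon}{\epsilon^2+|q|^2}\,(q_1dq_2-q_2dq_1).$$
Stokes' formula gives \eqref{eq:flux}. For $|q|\le\frac18$ we have
$$|\theta|=\frac{2\Lambda\epsilon|q|}{\epsilon^2+|q|^2},\qquad B=\frac{4\Lambda\epsilon^3}{(\epsilon^2+|q|^2)^2},\qquad\frac{|\theta|^2}{B}=\frac{\Lambda|q|^2}{\epsilon}.$$
Take $a=1$ and $\epsilon$ small. For $|q|<\sqrt{\epsilon/\Lambda}$ condition (a) holds. For $\sqrt{\epsilon/\Lambda}\le|q|\le\frac18$ we have $B>0$ and $|\theta|\le2\Lambda^{3/2}\epsilon^{1/2}$, so (b) holds. For $|q|\ge\frac18$ both $\theta$ and $B$ are $O(\epsilon)$, and (b) holds again.
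\end{proof}

\section{Exact Lagrangians and spectral invariants}

We collect the two rigidity statements that we need. Both concern untwisted cotangent bundles.

\subsection{Floer homology of exact Lagrangians}

By Abouzaid \cite{Ab} and Kragh \cite{Kr}, building on \cite{FSS,Na}, a closed connected exact Lagrangian in the cotangent bundle of a closed manifold is isomorphic, up to a shift, to the zero section in the Fukaya category over $\Z/2$. This is why its Floer homology with a fiber has rank one, which is the starting point of \cite{AOS}. It also shows that the Floer homology of two such Lagrangians is not zero. We need only the following special case.

\begin{thm}[\cite{Ab,Kr}]\label{thm:floer}
Any two embedded exact Lagrangian tori in $(T^*\T^2,d\lambda)$ intersect.
\end{thm}

This case also follows from \cite{DGI}, where such tori are shown to be Hamiltonian isotopic to the zero section.

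\subsection{Selectors and minimax values}

The selector of a Lagrangian controls its intersections with exact graphs. We use this only for Hamiltonian deformations of the zero section, where the construction by generating functions \cite{Ch,PPS,Vi} is available.

\begin{lem}\label{lem:minimax}
Let $Q$ be a closed connected manifold, let $L\subset T^*Q$ be Hamiltonian isotopic to the zero section, and let $S_L$ be a primitive of $\lambda|_L$. There is a function $f_L:Q\to\R$ with these properties.
\begin{enumerate}
\item $f_L(q)\in S_L(L\cap T_q^*Q)$ for every $q$.
\item For every $\rho\in C^\infty(Q)$ and $q_0\in Q$ there is a point $x=(q,-d\rho(q))\in L$ with
$$S_L(x)+\rho(q)\le f_L(q_0)+\rho(q_0).$$
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{LS1,Si}, $L$ has a generating function $S:Q\times\R^m\to\R$ that differs from a non-degenerate quadratic form on $\R^m$ by a function with bounded differential. After adding a constant, $S$ agrees with $S_L$ on the fiberwise critical set. Let $i$ be the index of the quadratic form. The $i$-th homology with $\Z/2$ coefficients of $\R^m$, relative to a very negative sublevel of $S(q,\cdot)$, has one non-zero class. Let $f_L(q)$ be its minimax value. This is a critical value of $S(q,\cdot)$, which gives (1).

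The inclusion of the fiber over $q_0$ sends this class to the non-zero class in degree $i$ of $Q\times\R^m$, relative to a very negative sublevel of $S+\rho$. The minimax value of the latter class is a critical value of $S+\rho$. It is at most $f_L(q_0)+\rho(q_0)$, since we may use cycles in the fiber over $q_0$. Critical points of $S+\rho$ correspond to the points of $L$ on the graph of $-d\rho$, which gives (2).
\end{proof}

\section{Non-displaceability on the two-torus}

We return to the notation of Section \ref{sec:infl}.

\begin{thm}\label{thm:criterion}
If $\theta$ is $\delta$-inflatable, then $W=W(\theta,\delta)$ is not displaceable in $(T^*\T^2,d\lambda)$.
\end{thm}

Suppose, for a contradiction, that $\varphi$ is a compactly supported Hamiltonian diffeomorphism with $\varphi(W)\cap W=\emptyset$. Let $\alpha$ be given by Proposition \ref{prop:infl} and put $\alpha'=(\varphi^{-1})^*\alpha$. Then $d\alpha'$ is supported in $\varphi(W)$. Consequently $\alpha'$ and $\varphi^*\alpha$ are both closed in a neighborhood of $W$.

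\subsection{Symmetry of the linking numbers}

The class of $\Gamma^*\alpha'$ measures how loops in the graph of $\theta$ link the image of this graph under $\varphi$. The class of $\Gamma^*\varphi^*\alpha$ measures the linking in the other direction. We have no bound for either class, but they are equal.

\begin{lem}\label{lem:link}
$[\Gamma^*\alpha']=[\Gamma^*\varphi^*\alpha]$ in $H^1(\T^2;\R)$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:infl}(1), $d\alpha$ is a non-zero multiple of a Thom form. So there is $m\ne0$ such that
\begin{equation}\label{eq:thom}
\int_{T^*\T^2}d\alpha\wedge\zeta=m\int_{\T^2}\Gamma^*\zeta
\end{equation}
for every closed two-form $\zeta$ defined near $W$.

Let $\eta$ be a closed one-form on $\T^2$. Outside a compact set $\alpha'=\alpha$, and so $\alpha\wedge\alpha'$ has compact support. Apply Stokes' formula to $\alpha\wedge\alpha'\wedge\eta$, and then change variables by $\varphi$:
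$$\int d\alpha\wedge\alpha'\wedge\eta=\int d\alpha'\wedge\alpha\wedge\eta=\int d\alpha\wedge\varphi^*\alpha\wedge\varphi^*\eta .$$
The form $\varphi^*\eta$ is cohomologous to $\eta$. Hence \eqref{eq:thom} gives
$$\int_{\T^2}\Gamma^*\alpha'\wedge\eta=\int_{\T^2}\Gamma^*\varphi^*\alpha\wedge\eta .$$
As $\eta$ is arbitrary, the lemma follows from Poincar\'e duality.
\end{proof}

\subsection{Straightening the inflated form}

\begin{lem}\label{lem:moser}
There is a diffeomorphism $\Psi$ of $T^*\T^2$, isotopic to the identity, such that $\Psi^*(\lambda+\alpha+\alpha')-\lambda$ is exact.
\end{lem}

\begin{proof}
Put $\lambda_u=\lambda+u\alpha$ for $u\in[0,1]$, and $\lambda_u=\lambda+\alpha+(u-1)\alpha'$ for $u\in[1,2]$. For $u\le1$ the form $d\lambda_u$ is symplectic by Proposition \ref{prop:infl}(4). For $u\ge1$ it equals $\omega+d\alpha$ outside $\varphi(W)$, and it equals $(\varphi^{-1})^*\big(\omega+(u-1)d\alpha\big)$ outside $W$. These two open sets cover $T^*\T^2$, so $d\lambda_u$ is again symplectic.

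On each of the two intervals define $V_u$ by $\iota_{V_u}d\lambda_u=-\partial_u\lambda_u$. Outside a fixed compact set, $d\lambda_u=\omega$ and $\partial_u\lambda_u=\alpha$. By Proposition \ref{prop:infl}(2), $V_u$ is therefore bounded for the complete flat metric. So it generates an isotopy $\Psi_u$ of $T^*\T^2$. Cartan's formula gives
$$\partial_u(\Psi_u^*\lambda_u)=d\,\Psi_u^*\big(\lambda_u(V_u)\big),$$
and we take $\Psi=\Psi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Consider the embeddings $j=\Psi^{-1}\circ\Gamma$ and $j'=\Psi^{-1}\circ\varphi\circ\Gamma$ of $\T^2$. Their images are disjoint, and both are homotopic to the zero section. Write $\equiv$ for equality up to exact forms. We have $\Gamma^*(\lambda+\alpha)=0$, $\varphi^*\lambda\equiv\lambda$ and $\varphi^*\alpha'=\alpha$. Lemma \ref{lem:moser} therefore gives
\begin{align*}
j^*\lambda&\equiv\Gamma^*(\lambda+\alpha+\alpha')=\Gamma^*\alpha',\\
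j'^*\lambda&\equiv\Gamma^*\varphi^*(\lambda+\alpha+\alpha')\equiv\Gamma^*(\lambda+\varphi^*\alpha+\alpha)=\Gamma^*\varphi^*\alpha .
\end{align*}
Both right-hand sides are closed, so $j$ and $j'$ are Lagrangian for $d\lambda$. By Lemma \ref{lem:link} their Liouville classes are equal. Let $\ell$ be the constant one-form in this class. Since $\pi\circ j$ and $\pi\circ j'$ are homotopic to the identity, the translation $p\mapsto p-\ell$ makes both tori exact. They remain disjoint, which contradicts Theorem \ref{thm:floer}.
\end{proof}

\section{Generalized graph selectors}\label{sec:sel}

From now on $M$ and $\sigma$ are arbitrary. We fix a Riemannian metric on $M$ and define Hamiltonian vector fields by $\iota_{X_F}\omega_\sigma=-dF$. If $K$ is compact, then so is $\widehat K$, by Carath\'eodory's theorem.

\subsection{Selectors prevent displacement}

The following smoothing lemma is standard in weak KAM theory; compare \cite{CIPP,FM}.

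\begin{lem}\label{lem:smooth}
Suppose that $K$ has a generalized graph selector, and let $\CO$ be a neighborhood of $\widehat K$. Then there is a smooth one-form $\theta$ on $\widetilde M$ with $d\theta=-\widetilde\sigma$ whose graph lies in $\widetilde\CO$.
\end{lem}

\begin{proof}
The fiberwise convex hulls of the open metric neighborhoods of $\widehat K$ are open, and they shrink to $\widehat K$. Choose one of them, $\CO_1$, with compact closure in the interior of $\CO$. Let $(\theta_0,f)$ be the selector, and let $(\chi_j)$ be a locally finite partition of unity on $\widetilde M$ with compact supports in coordinate charts.

In the $j$-th chart let $f_j$ be a mollification of $f$. At a point $q$, the covector $\theta_0(q)+df_j(q)$ is an average of the covectors $\theta_0(q)+df(q')$ with $q'$ near $q$. If the mollifier is narrow enough, almost all of these lie in the convex fiber of $\widetilde\CO_1$ over $q$, for every $q\in\operatorname{supp}\chi_j$. So their average lies there too. Now
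$$\theta=\theta_0+d\Big(\sum_j\chi_jf_j\Big)=\sum_j\chi_j(\theta_0+df_j)+\sum_j(f_j-f)\,d\chi_j .$$
The first sum lies in $\widetilde\CO_1$, and the second can be made uniformly as small as we please.
\end{proof}

\begin{prop}\label{prop:rigid}
If $K$ has a generalized graph selector, then $\widehat K$ is not displaceable.
\end{prop}

\begin{proof}
Suppose that the time-one map of a compactly supported Hamiltonian $F_t$ displaces $\widehat K$. It then displaces a bounded neighborhood $\CO$ of $\widehat K$. By Lemma \ref{lem:smooth}, applied to a smaller neighborhood, there are $\epsilon>0$ and a smooth form $\theta$ with $d\theta=-\widetilde\sigma$ such that
\begin{equation}\label{eq:tube}
\theta_q+\xi\in\widetilde\CO\qquad\text{for all } q\in\widetilde M \text{ and } |\xi|\le\epsilon .
\end{equation}
The translation $(q,\xi)\mapsto(q,\xi+\theta_q)$ pulls $\widetilde\omega_\sigma$ back to $d\lambda$. Let $G_t$ be the pull-back of $\widetilde F_t$ under this translation. Since $\theta$ is bounded, there is a constant $C$ with
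$$|G_t|\le C,\qquad|\partial_\xi G_t|\le C,\qquad|\xi\cdot\partial_\xi G_t|\le C .$$

Fix $q_0\in\widetilde M$ and a smooth proper function $\rho:\widetilde M\to[0,\infty)$ with $|d\rho|\le\epsilon$. Choose $b>\rho(q_0)+4C+\epsilon C$ and a regular value $b'>b+1$ of $\rho$. Let $N$ be the component of $\{\rho\le b'\}$ containing $q_0$. Let $Q$ be the double of $N$, or $N$ itself if it has no boundary. Choose a smooth function $\rho_Q$ on $Q$ that equals $\rho$ on $N\cap\{\rho\le b+1\}$ and exceeds $b+1$ elsewhere.

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,b]$ and to $0$ on $[b+1,\infty)$. Then $G'_t=\chi(\rho)\,G_t$ on $T^*N$ extends by zero to a compactly supported Hamiltonian on $T^*Q$. Let $L$ be the image of the zero section under its time-one map. A primitive $S_L$ is obtained by integrating $\xi\cdot\partial_\xi G'_t-G'_t$ along trajectories, so $|S_L|\le2C$.

By Lemma \ref{lem:minimax} there is a point $x=(q,-d\rho_Q(q))\in L$ with
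$$\rho_Q(q)\le\rho(q_0)+f_L(q_0)-S_L(x)\le\rho(q_0)+4C .$$
In particular $q\in N$. Along the trajectory of $G'$ that ends at $x$, the base point moves with speed at most $C$, so $\rho$ changes by at most $\epsilon C$. This trajectory therefore stays over $\{\rho<b\}$, where $G'=G$. We have found a trajectory of $G$ from the zero section to a covector of norm at most $\epsilon$. By \eqref{eq:tube} it gives a trajectory of $F$ from $\CO$ to $\CO$, a contradiction.
\end{proof}

\subsection{Discs of negative action}

Assume that $\pi(K)=M$. The support function
$$h_K(v)=\max\{p(v)\mid p\in K\cap T_q^*M\},\qquad v\in T_qM,$$
is sublinear on each fiber, bounded by a multiple of $|v|$, and upper semicontinuous on $TM$. It depends only on $\widehat K$. A \emph{disc} is a smooth map $u$ from the closed unit disc to $M$. With $\gamma(s)=u(e^{2\pi is})$, its \emph{action} is
$$\CA_K(u)=\int_0^1h_K(\dot\gamma)\,ds+\int u^*\sigma .$$
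We call $u$ \emph{negative} if $\CA_K(u)<0$. By Fatou's lemma this is a $C^1$-open condition. The next lemma is the usual construction of a subsolution from Ma\~n\'e's potential \cite{CIPP}.

\begin{lem}\label{lem:dual}
If $\pi(K)=M$ and there is no negative disc, then $K$ has a generalized graph selector.
\end{lem}

\begin{proof}
A sphere of non-zero $\sigma$-area would give a negative disc with constant boundary. So $\sigma$ vanishes on $\pi_2(M)$, and there is a form $\theta_0$ on $\widetilde M$ with $d\theta_0=-\widetilde\sigma$. Put $l=\widetilde h_K-\theta_0$ on $T\widetilde M$.

The integral of $l$ over a smooth loop in $\widetilde M$ is the action of a disc, so it is non-negative. The same holds for piecewise smooth loops, by reparametrization. Fix $q_0$ and let $f(q)$ be the infimum of the integrals of $l$ over paths from $q_0$ to $q$. Closing up the paths shows that $f$ is finite. For any path $c$ we have $f(c(1))-f(c(0))\le\int l(\dot c)$, so $f$ is locally Lipschitz. At a point $q$ of differentiability, upper semicontinuity gives $df(v)\le l(v)$ for all $v\in T_q\widetilde M$. This says that $\theta_0(q)+df(q)$ projects into $\widehat K$.
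\end{proof}

\begin{lem}\label{lem:embed}
If $n\ge4$ and there is a negative disc, then there is an embedded one.
\end{lem}

\begin{proof}
After a small perturbation, the negative disc $u$ has embedded boundary $\gamma$. Let $u_0$ be a small embedded disc. Choose a homotopy from the boundary of $u_0$ to $\gamma$ whose union with $u_0$ is homotopic to $u$ relative to $\gamma$. Since $n\ge4$, a generic such homotopy is an isotopy of embedded circles. Extend it to an ambient isotopy $\psi_t$. The embedded disc $\psi_1\circ u_0$ has boundary $\gamma$ and the same $\sigma$-area as $u$, so it has the same action.
\end{proof}

The proof of the following proposition is deferred to Section \ref{sec:plug}.

\begin{prop}\label{prop:half}
Let $n\ge3$ and let $Y$ be a nowhere vanishing vector field on $M$. Suppose that $\pi(K)=M$ and that there is an embedded negative disc. Then for every $C\ge0$ some compactly supported Hamiltonian diffeomorphism maps $\widehat K$ into $\{p(Y)<-C\}$.
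\end{prop}

\begin{cor}\label{cor:disp}
Let $n\ge3$ and $\chi(M)=0$. If $\pi(K)=M$ and there is an embedded negative disc, then $\widehat K$ is displaceable.
\end{cor}

\begin{proof}
There is a nowhere vanishing vector field $Y$. Proposition \ref{prop:half}, applied to $Y$ and to $-Y$, gives $\varphi_\pm$ with $\varphi_\pm(\widehat K)\subset\{\pm p(Y)<0\}$. Then $\varphi_-^{-1}\varphi_+$ displaces $\widehat K$.
\end{proof}

\section{Applications to Hamiltonian dynamics}

We can now prove the theorems of the Introduction. We first pass from sublevels to levels.

\begin{lem}\label{lem:level}
Let $H$ be Tonelli and $k>\max_q\min_pH(q,p)$. A compactly supported Hamiltonian diffeomorphism $\varphi$ that displaces $\Sigma_k$ also displaces $W_k$.
\end{lem}

\begin{proof}
Here $W_k$ is a disc bundle with connected boundary $\Sigma_k$ and connected unbounded complement. The connected set $\varphi(\Sigma_k)$ lies either in $\Int W_k$ or outside $W_k$. In the first case the complement of $W_k$ misses $\varphi(W_k)$, and so $\varphi(W_k)\subset\Int W_k$. This is impossible because $\varphi$ preserves volume. Hence $\varphi(\Sigma_k)\cap W_k=\emptyset$, and by symmetry $\Sigma_k\cap\varphi(W_k)=\emptyset$. The set $W_k\cap\varphi(W_k)$ is then open and compact, so it is empty.
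\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $|\cdot|_0$ denote the flat norm. Choose $\delta,\Lambda>0$ with
$$\{|p|_0\le\delta\}\subset W_{k_0},\qquad W_{k_1+1}\subset\{|p|_0<\Lambda\}.$$
Let $\theta$ and $\epsilon$ be given by Lemma \ref{lem:example}, and put $\sigma=d\theta$. Since $\sigma$ is exact, $c(H,\sigma)$ is finite. By \eqref{eq:flux}, every primitive of $-\widetilde\sigma$ has flat norm at least $\Lambda$ at some point of the circle $|q|=\epsilon$. Hence $c(H,\sigma)\ge k_1+1$.

The translation $p\mapsto p+\theta_q$ is a symplectomorphism from $(T^*\T^2,\omega_\sigma)$ to $(T^*\T^2,d\lambda)$. For $k\ge k_0$ the image of $W_k$ contains $W(\theta,\delta)$. So $W_k$ is not displaceable by Theorem \ref{thm:criterion}, and $\Sigma_k$ is not displaceable by Lemma \ref{lem:level}.
\end{proof}

\begin{rem}\label{rem:features}
In this example, let $k\in[k_0,k_1]$.
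\begin{enumerate}
\item Translation by a large constant one-form displaces $W_k$. So there is no topological or volume obstruction.
\item $W_k$ contains no closed Lagrangian that is exact for a primitive $\lambda+\theta+\eta$ of $\omega_\sigma$, with $\eta$ a closed one-form on $\T^2$. Indeed, the selector of \cite[Theorem 1.2]{AOS} would give a generalized graph selector of $W_k$, and Lemma \ref{lem:smooth} would give $c(H,\sigma)\le k$.
\item The product of $W_k$ with the zero section of $T^*S^1$ is displaceable in $T^*\T^3$. By \eqref{eq:flux} and the choice of $\Lambda$, the disc $\{|q|\le\epsilon\}\times\{0\}$ with the clockwise orientation is negative for this product, and Corollary \ref{cor:disp} applies.
\end{enumerate}
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:high}]
(a) If $K$ has a selector, apply Proposition \ref{prop:rigid}. Suppose that it has none. If $\pi(K)\ne M$, choose a function $f$ whose critical points all lie outside $\pi(K)$. Translation by a large multiple of $df$ displaces $\widehat K$, and its Hamiltonian can be cut off at infinity. If $\pi(K)=M$, Lemmas \ref{lem:dual} and \ref{lem:embed} give an embedded negative disc, and Corollary \ref{cor:disp} applies.

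(b) Write $c=c(H,\sigma)$. The set $W_k$ is compact and fiberwise convex. If it has a selector, then Lemma \ref{lem:smooth} gives $c\le k'$ for all $k'>k$. So for $k<c$ it has none, and by (a) both $W_k$ and $\Sigma_k$ are displaceable.

For $k>c$, the definition of $c$ provides a smooth selector of $W_k$, and $k>\max_q\min_pH$. By Proposition \ref{prop:rigid} and Lemma \ref{lem:level}, $\Sigma_k$ is not displaceable. Finally, a diffeomorphism displacing $\Sigma_c$ would displace all nearby levels, which we have just excluded.
\end{proof}

The last paragraph used no assumption on $n$ or $\chi(M)$, so it proves (I) in general. The remaining cases of (II) are the following.

\begin{ques}\label{q}
Does (II) hold on the Klein bottle, and on closed three-manifolds? By Corollary \ref{cor:disp}, in dimension three it holds whenever $W_k$ has an embedded negative disc. What is the exact energy at which the levels on $\T^2$ cease to be displaceable?
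\end{ques}

\section{Displacement into a half-space}\label{sec:plug}

It remains to prove Proposition \ref{prop:half}. All the maps we use are affine on the fibers.

\begin{lem}\label{lem:affine}
Let $\psi_t$, $t\in[0,1]$, be an isotopy of $M$ generated by $V_t$, and let $f\in C^\infty(M)$. Put $\beta=\int_0^1\psi_t^*(\iota_{V_t}\sigma)\,dt$. There is a compactly supported Hamiltonian diffeomorphism that maps $\widehat K$ onto a fiberwise convex compact set $K'$ with
\begin{equation}\label{eq:transform}
h_{K'}(v)=h_K(d\psi_1(v))+\beta(v)+df(v).
\end{equation}
Moreover $\CA_{K'}(u)=\CA_K(\psi_1\circ u)$ for every disc $u$.
\end{lem}

\begin{proof}
Hamilton's equations for $F_t=p(V_t)$ are affine in $p$. So its flow $\varphi_t$ is complete, and it covers $\psi_t$. Since $\lambda(X_{F_t})=F_t$, the Lie derivative of $\lambda$ along $X_{F_t}$ is $-\pi^*\iota_{V_t}\sigma$. Hence $\varphi_1^*\lambda=\lambda-\pi^*\beta$, which means that
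$$\varphi_1^{-1}(\psi_1(q),p)=(q,\psi_1^*p+\beta_q).$$
Compose $\varphi_1^{-1}$ with translation by $df$, which is generated by $-f\circ\pi$. Cutting off the Hamiltonians away from the trajectories of $\widehat K$, we obtain \eqref{eq:transform}. The last claim follows from $d\beta=\psi_1^*\sigma-\sigma$ and Stokes' formula.
\end{proof}

Let $\Delta$ be the closed unit ball of $\R^{n-1}$.

\begin{lem}\label{lem:boxes}
After multiplying $Y$ by a positive constant, there are finitely many disjoint embedded boxes $\Delta\times[0,5]\subset M$, with coordinates $(x,z)$ in which $Y=\partial_z$, and a closed ball $E\subset\Int\Delta$, such that every forward orbit of $Y$ meets $E\times\{0\}$ in one of the boxes.
\end{lem}

\begin{proof}
Choose finitely many small closed transversal discs whose interiors meet every forward orbit. We make them disjoint one at a time. Suppose that some have already been replaced by a disjoint family, and let $T$ be the next one, slightly enlarged. A short orbit segment starting at $x\in T$ meets the disjoint family in finitely many points. So for all times in some open interval, the flow moves a small disc around $x$ in $T$ off this family. Cover the original disc by the interiors of finitely many such small discs, and move them forward by pairwise distinct small times. This gives a larger disjoint family.

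Now thicken the discs by the flow for a short time and rescale $Y$. By compactness of $M$, slightly smaller concentric discs still meet every forward orbit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:half}]
We may assume that $K=\widehat K$, and we may replace $K$ by any set $K'$ given by Lemma \ref{lem:affine}. Fix boxes as in Lemma \ref{lem:boxes}. Let $D\subset\Delta$ be the disc of radius $\frac12$ about the origin in the $(x_1,x_2)$-plane, and let $R=x_1\partial_{x_2}-x_2\partial_{x_1}$. In each box consider $D\times\{2\}$ with its usual orientation and $D\times\{3\}$ with the opposite one.

\emph{Step 1: making these discs negative.} The given embedded negative disc has trivial normal bundle. So it has any number of disjoint parallel copies that are still negative. Since $M$ is connected and $n\ge3$, the disc theorem \cite{Pa} gives an isotopy of $M$ carrying the discs in the boxes to these copies, as parametrized discs. By Lemma \ref{lem:affine} we may assume that all the discs in the boxes are negative.

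Choose a one-form $\eta$ on $M$ with $d\eta=\sigma$ near the boxes. Translation by $\eta$ is a symplectomorphism from $\omega_\sigma$ to $\omega_{\sigma-d\eta}$. It preserves the action of discs and changes $p(Y)$ by a bounded amount. As $C$ is arbitrary, we may therefore assume that $\sigma=0$ on the boxes.

Now the integral of $h_K$ along the boundary of each disc is negative. An upper semicontinuous function on a circle with negative integral has a smooth majorant with negative integral, and this majorant differs from a negative constant by a derivative. The circles are disjoint and embedded. After a translation by a suitable $df$, we thus have
$$h_K(R)<0\ \text{ on }\partial D\times\{2\},\qquad h_K(-R)<0\ \text{ on }\partial D\times\{3\}.$$
By upper semicontinuity there are $\mu>0$, $\epsilon\in(0,\frac12)$ and a neighborhood $A\subset\Int\Delta$ of $\partial D$ such that, in every box,
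\begin{equation}\label{eq:neg}
\begin{aligned}
h_K(R)&\le-\mu\quad\text{on }A\times[2-\epsilon,2+\epsilon],\\
h_K(-R)&\le-\mu\quad\text{on }A\times[3-\epsilon,3+\epsilon].
\end{aligned}
\end{equation}
The set $K$ is fixed from now on.

\emph{Step 2: the plug.} We choose the following smooth data.
\begin{itemize}
\item A function $b:\Delta\to[0,1]$, compactly supported in $A$, invariant under the flow of $R$ and equal to $1$ near $\partial D$.
\item A function $\rho:[0,5]\to[0,1]$ that increases from $0$ to $1$ on $[2-\epsilon,2+\epsilon]$, decreases from $1$ to $0$ on $[3-\epsilon,3+\epsilon]$, and is locally constant elsewhere.
\item An isotopy $g_t$ of $\Delta$ starting at the identity, compactly supported in $\Int\Delta$, with $g_1(E)\subset\{b=1\}$.
\item A function $\nu:[0,5]\to[0,1]$ that vanishes near the endpoints and equals $1$ on $[1,4]$.
\end{itemize}
Let $\tau_s$ be the flow of $bR$. For $N\ge0$ define a diffeomorphism $\Psi_N$ of $M$ by
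$$\Psi_N(x,z)=\big(\tau_{N\rho(z)}(g_{\nu(z)}(x)),\,z\big)$$
in each box, and by the identity elsewhere. Replacing $\rho$ and $\nu$ by $t\rho$ and $t\nu$ gives an isotopy from the identity to $\Psi_N$ that is supported in the boxes. Since $\sigma$ vanishes there, the form $\beta$ of Lemma \ref{lem:affine} is zero for this isotopy.

Away from the parts $z\in[1,4]$ of the boxes, $\Psi_N=\Psi_0$. On those parts,
$$d\Psi_N(Y)=\big(\partial_z+N\rho'(z)\,b\,R\big)\circ\Psi_N .$$
Define a smooth function $w\ge0$ on $M$ by $w(x,z)=|\rho'(z)|\,b(g_1(x))$ in the boxes, and by $w=0$ elsewhere. Note that $b$ is invariant under $\tau_s$. Sublinearity of $h_K$ and \eqref{eq:neg} therefore give
\begin{equation}\label{eq:gain}
h_K(d\Psi_N(Y))\le C_0-N\mu\,w ,
\end{equation}
where $C_0$ is an upper bound for $h_K(Y)$ and $h_K(d\Psi_0(Y))$. None of $C_0$, $\mu$, $w$ depends on $N$.

\emph{Step 3: averaging.} Let $\phi_t$ be the flow of $Y$. Every forward orbit crosses $E\times[0,5]$ in some box, and so it meets $\{w>0\}$. By compactness there are $T>0$ and $w_0>0$ such that
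$$\overline w:=\frac1T\int_0^Tw\circ\phi_t\,dt\ge w_0\quad\text{on }M .$$
The function $f_0=\frac1T\int_0^T(T-t)\,w\circ\phi_t\,dt$ satisfies $df_0(Y)=\overline w-w$, by integration by parts. Apply Lemma \ref{lem:affine} to the isotopy ending at $\Psi_N$ and to $f=-N\mu f_0$. By \eqref{eq:transform} and \eqref{eq:gain}, the resulting set $K'$ satisfies
$$h_{K'}(Y)\le C_0-N\mu\,w-N\mu(\overline w-w)\le C_0-N\mu\,w_0 .$$
For large $N$ the right-hand side is less than $-C$, that is, $K'\subset\{p(Y)<-C\}$.
\end{proof}

\begin{thebibliography}{CIPP}

\bibitem[Ab]{Ab} M. Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class}, Invent. Math. 189 (2012).

\bibitem[AOS]{AOS} L. Amorim, Y.-G. Oh and J. Oliveira dos Santos, \emph{Exact Lagrangian submanifolds, Lagrangian spectral invariants and Aubry--Mather theory}, Math. Proc. Cambridge Philos. Soc. 165 (2018).

\bibitem[BF]{BF} Y. Bae and U. Frauenfelder, \emph{Continuation homomorphism in Rabinowitz Floer homology for symplectic deformations}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

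\bibitem[BS]{BS} P. Bernard and J. Oliveira dos Santos, \emph{A geometric definition of the Ma\~n\'e--Mather set and a theorem of Marie-Claude Arnaud}, Math. Proc. Cambridge Philos. Soc. 152 (2012).

\bibitem[BP]{BP} L. Butler and G. P. Paternain, \emph{Magnetic flows on Sol-manifolds: dynamical and symplectic aspects}, Comm. Math. Phys. 284 (2008).

\bibitem[Ch]{Ch} M. Chaperon, \emph{Lois de conservation et g\'eom\'etrie symplectique}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[CFP]{CFP} K. Cieliebak, U. Frauenfelder and G. P. Paternain, \emph{Symplectic topology of Ma\~n\'e's critical values}, Geom. Topol. 14 (2010), 1765--1870.

\bibitem[CIPP]{CIPP} G. Contreras, R. Iturriaga, G. P. Paternain and M. Paternain, \emph{Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values}, Geom. Funct. Anal. 8 (1998).

\bibitem[CMP]{CMP} G. Contreras, L. Macarini and G. P. Paternain, \emph{Periodic orbits for exact magnetic flows on surfaces}, Int. Math. Res. Not. (2004).

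\bibitem[DGI]{DGI} G. Dimitroglou Rizell, E. Goodman and A. Ivrii, \emph{Lagrangian isotopy of tori in $S^2\times S^2$ and $\mathbb CP^2$}, Geom. Funct. Anal. 26 (2016).

\bibitem[FM]{FM} A. Fathi and E. Maderna, \emph{Weak KAM theorem on non compact manifolds}, NoDEA 14 (2007).

\bibitem[FSS]{FSS} K. Fukaya, P. Seidel and I. Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008).

\bibitem[Kr]{Kr} T. Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M. Abouzaid, Geom. Topol. 17 (2013).

\bibitem[LM]{LM} F. Lalonde and D. McDuff, \emph{The classification of ruled symplectic $4$-manifolds}, Math. Res. Lett. 3 (1996).

\bibitem[LS1]{LS1} F. Laudenbach and J.-C. Sikorav, \emph{Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibr\'e cotangent}, Invent. Math. 82 (1985).

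\bibitem[LS2]{LS2} F. Laudenbach and J.-C. Sikorav, \emph{Hamiltonian disjunction and limits of Lagrangian submanifolds}, Int. Math. Res. Not. (1994).

\bibitem[Me]{Me} W. J. Merry, \emph{On the Rabinowitz Floer homology of twisted cotangent bundles}, Calc. Var. Partial Differential Equations 42 (2011).

\bibitem[Na]{Na} D. Nadler, \emph{Microlocal branes are constructible sheaves}, Selecta Math. 15 (2009).

\bibitem[Pa]{Pa} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).

\bibitem[PPS]{PPS} G. P. Paternain, L. Polterovich and K. F. Siburg, \emph{Boundary rigidity for Lagrangian submanifolds, non-removable intersections, and Aubry--Mather theory}, Mosc. Math. J. 3 (2003).

\bibitem[Po]{Po} L. Polterovich, \emph{An obstacle to non-Lagrangian intersections}, in The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[Sch]{Sch} F. Schlenk, \emph{Applications of Hofer's geometry to Hamiltonian dynamics}, Comment. Math. Helv. 81 (2006), 105--121.

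\bibitem[Si]{Si} J.-C. Sikorav, \emph{Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne}, Comment. Math. Helv. 62 (1987).

\bibitem[Su]{Su} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem[Vi]{Vi} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992).

\bibitem[Wi]{Wi} F. W. Wilson, \emph{On the minimal sets of non-singular vector fields}, Ann. of Math. 84 (1966).

\end{thebibliography}

\end{document}
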